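\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}

\newcommand{\bF}{{\mathbb F}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\End}{\mathrm{End}}

\newtheorem{defn}{Definition}[section]
\newtheorem{theorem}[defn]{Theorem}
\newtheorem{lemma}[defn]{Lemma}
\newtheorem{prop}[defn]{Proposition}

\title[Subgroup Growth]{Subgroup Growth in Finitely Presented Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that every regular function between $n^{\log n}$, the growth type of Chevalley groups over $\bF_p[[t]]$, and $2^{\sqrt n}$ is the subgroup growth type of a finitely presented group. We also reach types as slow as $n^{\log n/(\log\log n)^2}$, so the gap theorem for linear groups fails for finitely presented groups. The proof uses Steinberg groups to construct finitely presented groups whose profinite completions are, modulo the centre, infinite products of alternating groups.
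\end{abstract}

\maketitle

Write $s_n(G)$ for the number of subgroups of index at most $n$ in a group $G$ (open subgroups, if $G$ is profinite). We say that $G$ has {\em strict growth type} $f$ if $\log s_n(G)\asymp\log f(n)$ for large $n$. All logarithms are to base $2$. A basic question of the subject is which types occur in a given class of groups. The standard reference is the book of Lubotzky and Segal \cite{LS}.

Some classes have gaps. Shalev \cite{Sh} proves that no pro-$p$ group has growth type strictly between polynomial and $n^{\log n}$. The latter is the type of Chevalley groups over $\bF_p[[t]]$, where the constant in the exponent is estimated by Barnea and Guralnick \cite{BG}, by Ab\'ert, Nikolov and Szegedy \cite{ANS}, and by Capdeboscq, Kirkina and Rumynin \cite{CKR}. For finitely generated linear groups Lubotzky \cite{Lu} finds a gap between polynomial growth and $n^{\log n/\log\log n}$.

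These gaps disappear for arbitrary finitely generated groups. Lubotzky, Pyber and Shalev \cite{LPS} construct a group of type $n^{\log n/(\log\log n)^2}$. Segal \cite{Se} realises slower types by branch groups (see also \cite{Va}). Pyber \cite{P04} realises essentially all types above $n^{\log n}$ by means of products of alternating groups, and Kassabov and Nikolov \cite{KN} show that every topologically finitely generated product of alternating groups is the profinite completion of a finitely generated group.

None of these constructions provides a finite presentation. Among the open problems in \cite{LS}, Lubotzky and Segal ask which types occur for finitely presented groups. The standard examples give a sparse list: polynomial growth, $n^{\log n/\log\log n}$ for $SL_3(\bZ)$, $n^{\log n}$ for $SL_4(\bF_p[t])$, $2^{n^{1/d}}$ for the metabelian groups of Segal and Shalev \cite{SS}, and $n^n$ for free groups. In this article we fill in a large part of this list. Since $s_n(G)$ can be computed from a finite presentation, some computability assumption is unavoidable. ``Polynomial time'' always refers to integers written in binary.

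\begin{defn}
A function $f$ is {\em regular} if $\log f(n)/\log n$ is eventually non-decreasing, $\log f(2n)=O(\log f(n))$, and $\log\log f(2^k)=J(k)+O(1)$ for an integer function $J$ computable in polynomial time.
\end{defn}

Examples are listed in Appendix~\ref{table}. Our main result is as follows.

\begin{theorem}\label{thm1}
\begin{enumerate}
\item Let $f$ be regular, with $n^{\log n}\le f(n)\le 2^{\sqrt n}$ for large $n$. Then some finitely presented group has strict growth type $f$.
\item For every rational $\beta\in[0,2]$ some finitely presented group has strict growth type $n^{\log n/(\log\log n)^\beta}$.
\item A real number $\gamma\in[0,\frac12]$ equals $\limsup_n \log\log s_n(G)/\log n$ for some finitely presented group $G$ if and only if $\gamma$ is the upper limit of a computable sequence of rationals.
\end{enumerate}
\end{theorem}

To our knowledge, these are the first finitely presented groups with growth strictly between polynomial and $n^{\log n/\log\log n}$, and the first with growth faster than $n^{\log n}$ but slower than every $2^{n^\varepsilon}$.

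As in \cite{LPS} and \cite{P04}, we count subgroups in products of alternating groups. The new ingredient is that finitely many relations can force such a product.

\begin{theorem}\label{thm2}
Let $j$ be an integer function, computable in polynomial time, with $0\le j(m)\le m$. Put $N_m=10(64^m-1)$. There is a finitely presented perfect group $G$ whose profinite completion satisfies
$$\widehat G/Z(\widehat G)\cong \Alt(10)^2\times\prod_{m\ge1}\Alt(N_m)^{\mu_m},\qquad 8^{j(m)}\le\log\mu_m\le 8^{j(m)}+O(m).$$
\end{theorem}

The construction borrows several ideas. Machines are encoded in finite quotients by Slobodskoi \cite{Sl} and by Bridson and Wilton \cite{BW}, in order to prove undecidability. Our algebras are universal constructions in the style of Bergman \cite{Be}. Kassabov \cite{Ka} generates alternating groups from elementary matrices over finitely generated rings. Our group is modelled on Nekrashevych's alternating full groups \cite{Ne}, and we propagate commutation through additive relations as Baumslag does in \cite{Ba}.

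We do not claim that our groups are residually finite. The ranges below $n^{\log n/(\log\log n)^2}$ and above $2^{\sqrt n}$ remain open.

\section{Proof of Theorem~\ref{thm1}}
In this section we assume Theorem~\ref{thm2}. We need a counting lemma in the spirit of \cite{LPS} and \cite{P04}, allowing both multiplicities and double covers.

Let $P=\prod_i\Alt(\Omega_i)$ with $n_i=|\Omega_i|\ge10$, and let $\widetilde P$ be the product of the double covers. Let $\mu(N)$ be the number of $i$ with $n_i\le N$.

\begin{lemma}\label{count}
Suppose $\mu(N)\le N^{g(N)}$ for a non-decreasing function $g\ge1$. Then there is a constant $C$ such that for all $n,M\ge2$
$$\log s_n(\widetilde P)\le Cg(n)\log n+C\Big(M\mu(M)+\frac{\log n}{\log M}\Big)^2 .$$
\end{lemma}
\begin{proof}
Let $H\le P$ be open of index at most $n$. Join two points of $\Omega_i$ if some $3$-cycle in $H$ moves both, and call the connected components {\em blocks}. Then $H$ permutes the blocks and contains $\Alt(B)$ for each block $B$. Let $r_i$ be the number of blocks in $\Omega_i$, and $I$ the finite set of $i$ with $r_i\ge2$. We have $n_i\le n$ for $i\in I$. We factor out the remaining alternating groups, as they lie in $H$. We claim that, for a constant $C_0$,
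\begin{equation}\label{blocks}
\prod_{i\in I}n_i^{r_i}\le x:=C_0n^{22}.
\end{equation}

The group $\Alt(\Omega_i)$ is transitive on the partitions of $\Omega_i$ with the given block sizes. If there are $\pi_i$ of them, then $\prod\pi_i\le n$. Suppose $2\le r_i\le n_i^{1/3}$, and let $B$ be a largest block. Keep one point of $B$ fixed and exchange $r_i-1$ of its other points with representatives of the other blocks. This shows that
$$\pi_i\ge\binom{|B|-1}{r_i-1}\ge(n_i/r_i^2)^{r_i-1}\ge n_i^{r_i/6}.$$
So these indices contribute at most $n^6$ to (\ref{blocks}).

The finitely many indices with $n_i$ below a large absolute constant contribute at most $C_0$. For the rest we use a weighted form of Bochert's argument. Let $T$ be a set of representatives of their blocks. Give a point of $\Omega_i$ the weight $\log n_i$, and let $w$ be the weight of $T$. Among the subsets of $T$ supporting no non-identity element of $H$, choose $\Delta$ of maximal weight. If this weight is less than $w/2$, then $T\setminus\Delta$ supports some $h\in H$ moving a point $t$, and $\Delta\cup\{t\}$ supports some $h'\in H$ moving $t$. Then $[h,h']$ is a $3$-cycle supported in $T$, which is impossible.

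Put $\Delta_i=\Delta\cap\Omega_i$. The sets $\Delta_i$ with $|\Delta_i|\ge r_i/4$ therefore have total weight at least $w/4$. For them $|\Delta_i|\ge n_i^{1/3}/4$, so $|\Alt(\Delta_i)|\ge n_i^{|\Delta_i|/4}$. Since $H\cap\prod\Alt(\Delta_i)=1$, we get $w\le16\log n$. This proves (\ref{blocks}). In particular,
$$r:=\sum_{i\in I}r_i\le M\mu(M)+\log x/\log M .$$

By induction, at most $x^2$ sequences of integers greater than $1$ have product at most $x$. Hence there are at most $x^{2+g(n)}$ choices of $I$. There are then at most $x^2$ choices of the $r_i$ and the block sizes, and at most $n$ choices of the blocks. The stabiliser of the partition, taken modulo $\prod\Alt(B)$, embeds in $\Sym(2r)$. This group has $2^{O(r^2)}$ subgroups \cite{P93}, so there are $2^{O(r^2)}$ choices of $H$.

Finally, an open subgroup of $\widetilde P$ with image $H$ contains the factors outside $I$, because they are perfect. There are at most $2^{r^2}$ choices for its intersection with the centre $C_2^{I}$ of the remaining product. For each of them there are at most $|\mathrm{Hom}(H,C_2)|^{r}\le2^{2r^2}$ subgroups, since $\prod\Alt(B)$ is generated by $3$-cycles.
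\end{proof}

Let $G$ be given by Theorem~\ref{thm2}, and $P=\widehat G/Z(\widehat G)$. Every finite quotient of $G$ is a perfect central extension of a subproduct of $P$, hence a quotient of $\widetilde P$. Counting point stabilisers for the lower bound, we obtain
$$\mu(n)\le s_n(G)\le s_n(\widetilde P).$$
It remains to choose $j$. We always truncate $j(m)$ to the interval $[0,m]$.

(1) Take $j(m)=\lfloor J(6m)/3\rfloor$. The bounds on $f$ and its regularity give $\log\mu_m\asymp\log f(N_m)$, and then $\log\mu(n)\asymp\log f(n)$. Lemma~\ref{count} with $M=2$ gives $\log s_n(G)=O(\log f(n)+(\log n)^2)$, as required.

(2) If $\beta\le1$, take $8^{j(m)}\asymp m^2/(\log m)^\beta$. Then $\log\mu(n)\asymp(\log n)^2/(\log\log n)^\beta$. Apply Lemma~\ref{count} with $\log M=c(\log\log n)^{1/2}$, where $c$ is so small that $M\mu(M)\le\sqrt{\log n}$.

If $\beta>1$, take $8^{j(m)}\asymp m^{2/\beta}$, so that $\log\mu(n)\asymp(\log n)^{2/\beta}$. The upper bound follows in the same way with $\log M=c(\log\log n)^{\beta/2}$. For the lower bound choose $m\asymp(\log\log n)^{\beta/2}$ with $\mu_m\ge\log n$, and put $r=\lfloor\log n/(3\log N_m)\rfloor$. Fix three points in each of $r$ factors of degree $N_m$. Their pointwise stabiliser $K\le P$ has index at most $n$, and at least $3^{\lfloor r^2/4\rfloor}$ subgroups lie between $K$ and $K\times C_3^r$.

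(3) The condition is necessary because $s_n(G)$ is computable. Conversely, let $\gamma=\limsup\gamma_k$ for a computable sequence, which we may take in $[0,\frac12]$. Run a Turing machine printing this sequence for $\lfloor\log m\rfloor$ steps. Let $\gamma(m)$ be the last term completed, or $0$ if there is none, and take $j(m)=\lfloor2\gamma(m)m\rfloor$. Then $\limsup\log\log\mu(n)/\log n=\gamma$. Now apply Lemma~\ref{count} with $M=2$ and $g(N)=C_\varepsilon N^{\gamma+\varepsilon}$. This proves Theorem~\ref{thm1}.

\section{Pointed algebras and stack machines}
Algebras are associative and unital, over $\bF_2$.

\begin{defn}
A {\em pointed algebra} is a finitely presented algebra $R$ with an idempotent $e$ such that $eV\ne0$ for every non-zero finite $R$-module $V$. A finite module is {\em basic} if $\dim eV=1$.
\end{defn}

Applying the definition to $R/(ReR+J)$, we see that
\begin{equation}\label{full}
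ReR+J=R\quad\mbox{for every ideal $J$ of finite index.}
\end{equation}
A basic module $V$ is simple, because $e$ is non-zero on each composition factor. Its endomorphism field embeds in $\End(eV)=\bF_2$. Thus $R$ maps onto $\End(V)$, and $V$ is determined by its annihilator.

\begin{prop}\label{algebra}
For $j$ as in Theorem~\ref{thm2} there are a pointed algebra $(R,e)$ and an idempotent $e'\in R$ such that $\dim e'V=j(\dim V)$ for every basic module $V$, and the number of basic modules of dimension $m\ge1$ lies between $1$ and $2^{O(m)}$.
\end{prop}

We first control the dimensions alone.

\begin{lemma}\label{machine}
Let $\cS$ be a set of integer tuples $(a,c_0,\ldots,c_8)$ with $a\ge1$ and $0\le c_i\le a$, decidable in polynomial time. There is a pointed algebra $(R_1,e)$ with idempotents $e_0,\ldots,e_8$ such that
$$\cS=\{(\dim V,\dim e_0V,\ldots,\dim e_8V)\mid V\mbox{ is basic}\}.$$
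\end{lemma}
\begin{proof}
{\bf Step 1: a machine.} We use a non-deterministic machine with finitely many states, finitely many binary stacks and ten counters. An instruction $\alpha:q\to q'$ changes the state and performs one operation. It pushes a given bit, pops a given bit (if that bit is on top), adds $1$ to a counter, or doubles a counter. A run starts in a state $q_0$ with everything empty and ends in a state $q_1$.

Our machine guesses the binary digits of a tuple and checks that it lies in $\cS$, using two stacks as a Turing tape. It then loads the tuple into the counters by Horner's rule, all counters together, with a bounded number of steps per digit. So the possible outputs are exactly the elements of $\cS$. Define the size of a configuration as one plus the sum of the stack lengths and the counters. Each tuple in $\cS$ is output by a run in which the sizes add up to $O((\log 2a)^{O(1)}+a)$. This is at most $Ka$ for a constant $K$.

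{\bf Step 2: instructions as functors.} An {\em object} is a finite-dimensional space $H$ together with, for each stack or counter $k$, a finite-dimensional space $U_k$ and linear maps
$$\iota:H\to U_k,\qquad \pi:U_k\to H,\qquad t,s,s':U_k\to U_k.$$
Objects are representations of a quiver, so the Krull--Schmidt theorem holds. For each $k$ we define additive functors $P_0,P_1,D$, which change only the data $(U,\iota,\pi,t,s,s')$ at $k$. They replace these data by
\begin{align*}
P_b:&\quad H\oplus U,\ \ \begin{pmatrix}1\\0\end{pmatrix},\ \ (1\ \ 0),\ \ \begin{pmatrix}b&\pi\\ \iota&t\end{pmatrix},\ \ \begin{pmatrix}0&0\\0&s\end{pmatrix},\ \ \begin{pmatrix}0&0\\0&s'\end{pmatrix};\\
D:&\quad U\oplus U,\ \ \begin{pmatrix}\iota\\0\end{pmatrix},\ \ (\pi\ \ 0),\ \ \begin{pmatrix}t&s\\ s'&0\end{pmatrix},\ \ \begin{pmatrix}0&1\\0&0\end{pmatrix},\ \ \begin{pmatrix}0&0\\1&0\end{pmatrix}.
\end{align*}
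These functors are fully faithful. Indeed, for $P_b$ the new $\iota,\pi$ force a morphism to have the form $h\oplus u$ on $H\oplus U$, where $h$ is its component on $H$. For $D$ the new $s,s'$ force the form $u\oplus u$. In both cases the remaining conditions say that $(h,u)$ respects the old data. Consequently the functors preserve indecomposability and reflect isomorphism. Functors at different $k$ commute.

Let $E(H)$ be the object with all $U_k=0$. We represent a configuration by applying functors to $E(\bF_2)$. At a stack we apply the $P_b$ that spell its contents. At a counter we apply $P_1$ and $D$ according to the operations performed on it. Then $\dim U_k$ is the length of the stack or the value of the counter. The top bit of a non-empty stack is $\pi t\iota$. So if $P_bN$ represents a configuration, where $P_b$ is applied at a stack, then $b$ is on top of that stack and $N$ represents the result of popping it.

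Attach two functors $(F^-_\alpha,F^+_\alpha)$ to each instruction $\alpha$: $(\mathrm{id},P_b)$ to a push, $(P_b,\mathrm{id})$ to a pop, and $(\mathrm{id},P_1)$ or $(\mathrm{id},D)$ to a counter operation.

{\bf Step 3: the algebra.} Consider the following structure on a space $V$:
\begin{itemize}
\item idempotent operators $e,e_0,\ldots,e_8$ on $V$;
\item objects $M_\alpha$, one for each instruction, and an object $Z$, all of whose spaces are given as images of idempotent operators on $V^K$;
\item linear isomorphisms of $V,e_0V,\ldots,e_8V$ with the ten counter spaces of $Z$;
\item for each state $q$, an isomorphism of objects
\begin{equation}\label{flow}
E(eV)^{[q=q_0]}\oplus\bigoplus_{\alpha:\,\cdot\to q}F^+_\alpha M_\alpha\ \cong\ Z^{[q=q_1]}\oplus\bigoplus_{\alpha:\,q\to\cdot}F^-_\alpha M_\alpha ,
\end{equation}
where a bracket is $1$ or $0$ according to whether its condition holds.
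\end{itemize}
Include the inverses of the isomorphisms in the structure. It then consists of finitely many matrices over $\End(V)$, subject to finitely many equations. Take the matrix entries as generators and the equations as relations of $R_1$.

Let $V$ be a finite $R_1$-module. Decompose each $M_\alpha$ into indecomposables. For each summand $N$, with $\alpha:q\to q'$, draw an edge from $(q,F_\alpha^-N)$ to $(q',F_\alpha^+N)$, where objects are taken up to isomorphism. Counting the summands in (\ref{flow}) over all $q$, we see that $Z$ has exactly $\dim eV$ indecomposable summands. If $eV=0$, then $Z=0$ and so $V=0$. Thus $R_1$ is pointed.

If $\dim eV=1$, then (\ref{flow}) says that the edges form a unit flow from $(q_0,E(\bF_2))$ to $(q_1,Z)$. So they contain a directed path between these vertices. By Step 2 and induction along it, the path represents a run. Hence the dimension tuple of $V$ lies in $\cS$.

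Conversely, take a tuple in $\cS$ and a run as in Step 1. Each step using $\alpha$ leads from $F^-_\alpha N$ to $F^+_\alpha N$ for some object $N$ of the run. Let $M_\alpha$ be the sum of these $N$, and let $Z$ be the last object. All spaces have dimension at most $Ka$, so the structure can be realised on $V=\bF_2^a$ with $\dim eV=1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{algebra}]
Apply Lemma~\ref{machine} to the set of tuples with
$$j(m)=ac_0+c_1+\cdots+c_4,\qquad\mbox{where } m=a^2+c_1+\cdots+c_8 .$$
Every $m\ge1$ occurs. This is clear for $m=1$. Otherwise choose $a$ with $a^2+a\le m\le a^2+3a+1$, and put $c_0=\min(a,\lfloor j(m)/a\rfloor)$. Then $0\le j(m)-ac_0\le m-a^2\le4a$, so suitable $c_1,\ldots,c_8$ exist.

Let $R_2$ be $R_1\otimes R_1$ with an adjoined involution that exchanges the factors. By (\ref{full}), both $R_1\otimes R_1$ and $R_2$ are pointed by $e\otimes e$. On a basic $R_2$-module $M$, the two copies of $R_1$ commute and generate $\End(M)$. Hence their images are full matrix algebras over $\bF_2$, and $M=V\otimes V'$ with $V,V'$ basic. The involution forces $V\cong V'$ and must act as the flip. So the basic $R_2$-modules are exactly the modules $V\otimes V$.

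Let $R$ be the finitely presented algebra whose modules are the spaces $M\oplus M_1\oplus\cdots\oplus M_8$, with an $R_2$-module structure on $M$ and isomorphisms $M_i\cong(e_i\otimes e)M$. It is pointed by the operator $e\otimes e$ on $M$. Let $e'$ be the projection onto $(e_0\otimes1)M\oplus M_1\oplus\cdots\oplus M_4$. The dimensions are as required. A basic $R$-module of dimension $m$ is determined by an $R_1$-module of dimension at most $\sqrt m$, and there are $2^{O(m)}$ of these.
\end{proof}

\section{Proof of Theorem~\ref{thm2}: the Presentation}
Fix $R,e,e'$ as in Proposition~\ref{algebra}.

\subsection{The Steinberg group}
The group $\St_n(R)$ has generators $x_{ik}(r)$ for $1\le i\ne k\le n$ and $r\in R$. They are additive in $r$ and satisfy $[x_{ik}(r),x_{kl}(s)]=x_{il}(rs)$ for $i\ne l$, while $x_{ik}(r)$ and $x_{hl}(s)$ commute if $k\ne h$ and $i\ne l$. Put $\Gamma=\St_6(R)$ and $\Lambda=\St_3(R)$. Both groups are perfect and finitely generated. We use two published results.
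\begin{itemize}
\item If $R$ is a finitely presented ring and $n\ge4$, then $\St_n(R)$ is finitely presented \cite{KM}.
\item The natural map $\St_6(M_m(\bF_2))\to SL_{6m}(\bF_2)$ is an isomorphism. Indeed, by stability for rings of stable rank one \cite{vdK}, its kernel is $K_2(M_m(\bF_2))=K_2(\bF_2)=1$.
\end{itemize}

For an $R$-module $V$ put $W=V^3$. The group $\Gamma$ acts on $V^6=W\oplus W$. The index sets $\{1,2,3\}$ and $\{4,5,6\}$ give homomorphisms $\lambda\mapsto\lambda_1$ and $\lambda\mapsto\lambda_2$ from $\Lambda$ to $\Gamma$, with commuting images $\Lambda_1,\Lambda_2$. For $b\in M_3(R)$ put
$$u_1(b)=\prod x_{i,k+3}(b_{ik}),\qquad u_2(b)=\prod x_{i+3,k}(b_{ik}),\qquad u_i=u_i(1),\qquad\omega=u_1u_2u_1 .$$
Thus $u_1(b)$ sends $(w_1,w_2)$ to $(w_1+bw_2,w_2)$, and $\omega$ exchanges $w_1$ and $w_2$.

Write $\bar\lambda$ for the matrix of $\lambda$. The Steinberg relations show that $u_i(b)$ is additive in $b$, that $\lambda_iu_i\lambda_i^{-1}=u_i(\bar\lambda)$, and that $u_i$ commutes with $\lambda_1\lambda_2$. The matrices $\bar\lambda$ span $M_3(R)$ additively, so $\Gamma=\langle\Lambda_1,\Lambda_2,u_1,u_2\rangle$.

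\subsection{Models}
Let $A=\Alt(10)$. We call the points $1,\ldots,10$ {\em slots}. Start with the finitely presented perfect group
$$F=(\Gamma^{10}\rtimes A)*A*A .$$
Denote the embeddings of the last two factors by $\xi_1,\phi_1:A\to F$. The letter $A$ alone refers to the first copy. Write $\gamma^{(i)}$ for $\gamma\in\Gamma$ placed in slot $i$. We identify $\gamma$ with the diagonal element $\prod_i\gamma^{(i)}$, which commutes with $A$. The group $\Gamma$ acts on homomorphisms from $A$ by conjugation: $(\gamma\beta)(a)=\gamma\beta(a)\gamma^{-1}$. Put $\xi_2=\omega\xi_1$ and $\phi_2=\omega\phi_1$.

Let $V$ be basic or zero. Put $O_V=V^6\setminus\{0\}$ in the first case and $O_V=\{0\}$ in the second. Let $\ell:W\to\bF_2$ be the linear functional that equals $1$ at $(v_1,v_2,v_3)$ exactly when $ev_1\ne0$. Let $\varphi:W\to\bF_2$ be any function with $\varphi(w)=\varphi(e'w)$.

The {\em model} $(V,\varphi)$ is the following action of $F$ on $O_V\times\{1,\ldots,10\}$. The group $A$ permutes the slots, and $\gamma^{(i)}$ acts by $\gamma$ in slot $i$ only. On the row $\{(w_1,w_2)\}\times\{1,\ldots,10\}$, the element $\xi_1(a)$ acts as $a$ if $\ell(w_1)=1$, and trivially otherwise. The element $\phi_1(a)$ acts likewise, with $\varphi$ in place of $\ell$.

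\begin{lemma}\label{models}
The image of $F$ in each model is the alternating group, and different models have different kernels.
\end{lemma}
\begin{proof}
The image consists of even permutations, as $F$ is perfect. The $\Gamma$-translates of $\ell(w_1)$ separate the points of $O_V$. Taking commutators of the conjugates of $\xi_1(A)$ and $\{\xi_1(a)^{-1}a\}$, we obtain the alternating group of each row. Conjugating by $\Gamma^{10}$, we obtain all $3$-cycles that meet three slots, and these generate the alternating group.

The kernel on $\Gamma$ determines the annihilator of $V$, hence $V$. If $(V,\varphi)$ and $(V,\varphi')$ have the same kernel, they differ by an automorphism of the alternating group. It fixes the images of $\Gamma^{10}\rtimes A$ and $\xi_1(A)$, which generate. So $\varphi=\varphi'$.
\end{proof}

A basic module of dimension $m$ has $2^{8^{j(m)}}$ models, each of degree $N_m$. The zero module has two models. Therefore $\widehat F$ maps onto a product $P$ of the form stated in Theorem~\ref{thm2}.

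\subsection{Switches and relations}
For a set $S$ of slots let $F_S$ be generated by the $\gamma^{(i)}$ with $i\in S$, together with $\Alt(S)$, $\xi_1(\Alt(S))$ and $\phi_1(\Alt(S))$. Our first relations are:
\begin{enumerate}
\item[(R1)] $F_S$ and $F_T$ commute whenever $S\cap T=\emptyset$.
\end{enumerate}
Let $Q$ be a quotient of $F$ satisfying (R1), and let $Q_S$ be the image of $F_S$. Note that $\Gamma$ normalises $Q_S$.

\begin{defn}
A {\em switch} is a homomorphism $\beta:A\to Q$ such that $a\beta(c)a^{-1}=\beta(aca^{-1})$ for all $a,c\in A$, and $\beta(\Alt(S))\le Q_S$ whenever $|S|\ge5$. A {\em frame} is a finite set $Y$ of non-trivial switches with pairwise commuting images such that $\prod_{y\in Y}y(a)=a$ for all $a$. A family of switches is {\em compatible} if, for some frame $Y$, each member has the form $\beta_B=\prod_{y\in B}y$ with $B\subseteq Y$.
\end{defn}

One should think of a switch as a Boolean variable. The group $\Gamma$ acts on switches. Every switch $\beta$ has a complement $\bar\beta(a)=\beta(a)^{-1}a$, which is a switch whose image centralises $\beta(A)$.

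As $A$ is simple, a frame $Y$ embeds $A^Y$ in $Q$. Given a compatible family, merge the elements of $Y$ that it does not separate. We call the result the frame {\em generated} by the family. Since $[\beta_B(A),\beta_{B'}(A)]=\beta_{B\cap B'}(A)$, its members correspond to the simple factors of the group generated by $A$ and the images of the family. So it depends only on the family. For compatible $\beta,\delta$ we may therefore define $\beta\wedge\delta$, $\beta+\delta$ and $\delta\le\beta$ by intersection, symmetric difference and inclusion of subsets. These notions are $\Gamma$-equivariant. The {\em value} $\beta_B[y]\in\bF_2$ is $1$ if $y\in B$ and $0$ otherwise.

We call $\gamma\in\Gamma$ {\em idle} on a switch $\beta$ if every $\gamma^{(i)}$ centralises $\beta(A)$. In that case $\gamma\beta=\beta$, and $\sigma\gamma\sigma^{-1}$ is idle on $\sigma\beta$ for every $\sigma\in\Gamma$.

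Let $G$ be the quotient of $F$ by (R1) and the following relations.
\begin{enumerate}
\item[(R2)] $\xi_1,\xi_2,\phi_1,\phi_2$ are compatible switches.
\item[(R3)] For $\{i,k\}=\{1,2\}$, both $\Lambda_k$ and $u_k$ fix $\xi_i$ and $\phi_i$, and $u_i\xi_i=\xi_1+\xi_2$.
\item[(R4)] $\tau:=x_{21}(e)$ is idle on $\bar\xi_1$.
\item[(R5)] $u_1(1-e')$ fixes $\phi_1$.
\end{enumerate}
To impose (R2), take a presentation of the finite group $A^{\bF_2^4}$ in terms of its diagonal copy of $A$ and the four diagonal copies supported where a given coordinate equals $1$. Substitute $A,\xi_1,\xi_2,\phi_1,\phi_2$ for these copies. The sixteen factors are then switches: their subgroups $\Alt(S)$, for $|S|\ge5$, are obtained by taking commutators inside $G_S$.

All subgroups occurring in (R1)--(R5) are finitely generated, so $G$ is finitely presented. The relations hold in every model. For (R1) and (R4) this is because the permutations involved have disjoint supports. Relations (R2), (R3) and (R5) are immediate from the functions $\ell(w_i)$ and $\varphi(w_i)$ that describe $\xi_i$ and $\phi_i$. Thus $\widehat G$ maps onto $P$.

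\section{Proof of Theorem~\ref{thm2}: Finite Quotients}
\begin{prop}\label{quot}
Every finite quotient $Q$ of $G$ with trivial centre factors through $P$.
\end{prop}

This implies Theorem~\ref{thm2}. Indeed, a perfect group modulo its centre has trivial centre. So the kernel of $\widehat G\to P$ is central in every finite quotient, and it equals $Z(\widehat G)$. For the rest of the section we work in a fixed $Q\ne1$ as in the proposition.

\subsection{Compatibility}
\begin{lemma}\label{pair}
\begin{enumerate}
\item If $\delta\le\beta$ and $\delta'\le\bar\beta$, then $\delta$ and $\delta'$ have commuting images and are compatible.
\item If $\gamma$ is idle on $\beta$ and $\delta\le\beta$, then $\gamma$ is idle on $\delta$.
\item A pairwise compatible family of switches is compatible.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $c,c'$ be $3$-cycles. Choose $a\in A$ so that $aca^{-1}\in\Alt(S)$ and $c'\in\Alt(T)$ for disjoint $5$-sets $S,T$. Conjugation by $\beta(a)$ takes $\delta(c)$ into $Q_S$ and fixes $\delta'(c')\in Q_T$. By (R1), $\delta(c)$ and $\delta'(c')$ commute. Now the non-trivial switches among $\delta$, $\delta'$ and the complement of $\delta\delta'$ form a frame.

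(2) The element $\gamma^{(i)}$ centralises $\beta(A)$ and $\delta(\Alt(S))$, where $S$ consists of the other nine slots. These subgroups generate a group containing $\delta(A)$.

(3) Enlarge the family by the natural map $A\to Q$ and by all complements. Let $K$ be the perfect group generated by the images of its members. For a member $\beta$, let $K_\beta\le K$ be generated by the groups $(\beta\wedge\delta)(A)$, as $\delta$ runs over the family. Then $K=K_\beta K_{\bar\beta}$, and the two factors commute by (1).

We thus get a direct decomposition of the centreless group $K/Z(K)$ for each $\beta$. Direct decompositions of a centreless finite group have a common refinement, obtained by intersecting the factors. Index its non-trivial factors by a set $Y$. The projection to any one of them kills $\beta$ or $\bar\beta$, for each $\beta$. So that factor is the image of $A$. Hence $K/Z(K)=A^Y$, and each $\beta$ is diagonal on a subset of $Y$. These subsets separate $Y$.

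For $|S|\ge5$, the subgroup $L\le Q_S$ generated by all $\beta(\Alt(S))$ therefore maps onto $\Alt(S)^Y$. Now $K$ is a quotient of $\widetilde A^Y$, where $\widetilde A$ is the double cover, and the preimage of $\Alt(S)$ in $\widetilde A$ is perfect. So $LZ(K)$ is perfect, and $Z(K)\le L\le Q_S$. As $S$ is arbitrary, $Z(K)$ centralises every $Q_T$ with $|T|=3$. These generate $Q$, so $Z(K)=1$. Thus $K=A^Y$, and its factors form the required frame.
\end{proof}

\begin{lemma}\label{frame}
Let $\cX=\Lambda_1\xi_1\cup\Lambda_2\xi_2$. Then $\cX\cup\{\phi_1,\phi_2\}$ is compatible, and the frame $Y$ generated by $\cX$ is $\Gamma$-invariant.
\end{lemma}
\begin{proof}
Let $\{i,k\}=\{1,2\}$. We have $\lambda_i\xi_i=\lambda_1\lambda_2\xi_i$, and $\lambda_1\lambda_2$ commutes with $u_1$ and $u_2$. So (R3) gives
\begin{equation}\label{add}
u_i(\lambda_i\xi_i)=\lambda_1\xi_1+\lambda_2\xi_2,\qquad \Lambda_k\mbox{ and }u_k\mbox{ fix }\lambda_i\xi_i .
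\end{equation}
Let $\beta\in\Lambda_1\xi_1\cup\{\phi_1\}$. By (R2) and (R3), $\beta$ is compatible with $\xi_2$. It is fixed by $\Lambda_2$ and $u_2$, so it is also compatible with $\lambda_2\xi_2$ and with $\lambda_1\xi_1+\lambda_2\xi_2$. By Lemma~\ref{pair}(3) it is compatible with their sum $\lambda_1\xi_1$. The same holds with the indices exchanged. Lemma~\ref{pair}(3) now gives the first assertion, and (\ref{add}) gives the second.
\end{proof}

\subsection{Orbits and stabilisers}
\begin{lemma}\label{orbit}
Every $\Gamma$-orbit $O\subseteq Y$ is isomorphic to $O_V$ for a basic or zero module $V$, in such a way that $\xi_1[(w_1,w_2)]=\ell(w_1)$.
\end{lemma}
\begin{proof}
Identify $y\in O$ with the pair of functions $w_i:\Lambda\to\bF_2$ given by $w_i(\lambda)=\xi_i[\lambda_iy]$. By (\ref{add}), $\Lambda_i$ acts on $w_i$ by translation, $u_i$ replaces $w_i$ by $w_1+w_2$, and neither changes the other function. Let $W$ be the span of all the functions that occur. It is a finite $\Lambda$-module. The span of $O$ is invariant under $u_1$ and $u_2$, so it equals $W\oplus W$, and $\Gamma$ acts on it linearly.

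If a sum of matrices $\bar\lambda$ is zero, then the corresponding product of the elements $\lambda_1u_1\lambda_1^{-1}$ is trivial in $\Gamma$. So the sum of these $\lambda$ acts as zero on $W$. Hence $W$ is an $M_3(R)$-module. Thus $W=V^3$ for a finite $R$-module $V$, and $\Gamma$ acts naturally on $V^6$. Write $\xi_1[(w_1,w_2)]=\ell'(w_1)$, where $\ell'$ is evaluation at $1\in\Lambda$.

Suppose $V\ne0$, and choose $(w_1,w_2)\in O$ with $w_2\ne0$. Then $W'=M_3(R)w_2$ contains a vector $v$ with $\ell'(v)=1$. For $w\in\Lambda w_1+W'$, the point $(w+\ell'(w)v,\,w_2)$ lies in $O$, and $\xi_1$ has value $0$ there. By (R4) and Lemma~\ref{pair}(2), $\tau$ fixes this point. With $\epsilon=\mathrm{diag}(e,0,0)$, this means
$$\epsilon w=\ell'(w)\,\epsilon v .$$
The set $\Lambda w_1+W'$ spans $W$, so this identity holds on all of $W$. As $R$ is pointed, $\epsilon W\ne0$. Therefore $\dim eV=1$ and $\ell'=\ell$. Finally, $\Gamma$ maps onto $SL(V^6)$, so $O=O_V$.
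\end{proof}

\begin{lemma}\label{idle}
The stabiliser in $\Gamma$ of any $y\in Y$ is idle on $y$.
\end{lemma}
\begin{proof}
Let $y\in O=O_V$, and let $I$ be the annihilator of $V$. The elements that are idle on every point of $O$ form a normal subgroup $C$ of finite index in $\Gamma$. By the Steinberg relations, $J=\{r\mid x_{ik}(r)\in C\}$ is an ideal of finite index, independent of $i$ and $k$.

Let $r\in I$. Then $x_{13}(r)$ fixes $O$ pointwise. By (R4), the commutator $x_{23}(er)=[\tau,x_{13}(r)]$ is idle on every point $(v_1,\ldots,v_6)\in O$ with $ev_1=0$. It also commutes with $\langle x_{14}(1),x_{41}(1)\rangle$. This group moves any point of $O$ to a point with $ev_1=0$, since one of $ev_1$, $ev_4$, $ev_1+ev_4$ vanishes. Hence $er\in J$. By (\ref{full}),
$$I=(ReR+J)I\subseteq J .$$
So $C$ contains the kernel of $\Gamma\to\St_6(R/I)=SL(V^6)$. This settles the case $V=0$.

If $V\ne0$, the stabiliser of $y$ in $SL(V^6)$ is generated by transvections. Each of them is the image of some $\sigma\tau\sigma^{-1}$. Then $\tau$ fixes $\sigma^{-1}y$, so $\xi_1[\sigma^{-1}y]=0$. By (R4), $\sigma\tau\sigma^{-1}$ is idle on $y$.
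\end{proof}

\begin{lemma}\label{labels}
There is a $\Gamma$-invariant frame $Y'$, refining the frame generated by $Y$ and $\phi_1$, with the following properties. The stabiliser of each $z\in Y'$ is idle on $z$. Each orbit is isomorphic to $O_V$ for some model $(V,\varphi)$, with $\xi_1$ and $\phi_1$ taking the values $\ell(w_1)$ and $\varphi(w_1)$.
\end{lemma}
\begin{proof}
By Lemma~\ref{frame}, $Y\cup\{\gamma\phi_1,\gamma\phi_2\}$ is compatible for each $\gamma\in\Gamma$. Let $y\in O_V\subseteq Y$ and $w\in W$. Choose $\gamma$ such that $\gamma^{-1}y$ has first component $w$, and put
$$\psi(y,w)=y\wedge\gamma\phi_1 .$$
This does not depend on $\gamma$. Indeed, $\langle\Lambda_2,u_2\rangle$ fixes $\phi_1$ and is transitive on the points of $O_V$ with first component $w$. Given another choice $\gamma'$, we can thus find $\sigma$ in this group such that $\kappa=\gamma'\sigma\gamma^{-1}$ fixes $y$. By Lemmas~\ref{idle} and~\ref{pair}(2),
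$$y\wedge\gamma\phi_1=\kappa(y\wedge\gamma\phi_1)=y\wedge\gamma'\phi_1 .$$

If $w\ne w'$, choose $\gamma$ with $\gamma^{-1}y=(w,w')$. Then $\psi(y,w)=y\wedge\gamma\phi_1$ and $\psi(y,w')=y\wedge\gamma\phi_2$ are compatible. If $y\ne y'$, then $\psi(y,w)$ and $\psi(y',w')$ are compatible by Lemma~\ref{pair}(1). By Lemma~\ref{pair}(3), $Y$ and all the $\psi(y,w)$ generate a frame $Y'$. It is invariant, because $\gamma\psi(y,w)=\psi(\gamma y,w)$.

Let $z\in Y'$ with $z\le y\in O_V$. The stabiliser of $y$ is idle on $z$, so it is the stabiliser of $z$. Hence $\Gamma z\cong O_V$. The function $\varphi(w)=\psi(y,w)[z]$ depends only on the orbit $\Gamma z$, and $\phi_1$ takes the value $\varphi(w_1)$ at $(w_1,w_2)$. By (R5), $\varphi(w_1+(1-e')w_2)=\varphi(w_1)$. Taking $w_1=w_2=w$ gives $\varphi(e'w)=\varphi(w)$.
\end{proof}

\subsection{Recognising the alternating groups}
By Lemma~\ref{labels}, $Y'\times\{1,\ldots,10\}$ is a disjoint union of models $X_O=O\times\{1,\ldots,10\}$, one for each orbit $O$. Let $\rho:G\to\prod_O\Alt(X_O)$ be the resulting action. We construct a homomorphism $\theta:\prod_O\Alt(X_O)\to Q$ such that $\theta\rho$ is the quotient map.

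Call a subset of $X_O$ {\em spread} if its points lie in different slots. A spread set of size ten has the form $\{(\gamma_iz,i)\mid 1\le i\le10\}$ with $z\in O$. Identify its alternating group with $A$, and map it to $Q$ by
\begin{equation}\label{section}
a\mapsto g\,z(a)\,g^{-1},\qquad g=\prod_i\gamma_i^{(i)} .
\end{equation}
Since stabilisers are idle, this map does not depend on the choice of $z$ and the $\gamma_i$. By (R1), the image of a $3$-cycle depends only on that cycle, and not on the other seven points. So every spread $3$-cycle $t$ determines an element $[t]\in Q$. On any one spread set, $t\mapsto[t]$ extends to a homomorphism.

If spread $3$-cycles $t,t'$ are disjoint, possibly in different orbits, then $[t]$ and $[t']$ commute. Suppose first that they share at most one slot. Conjugating by $\Gamma^{10}$, we can move each of them into a single row. They then commute, because $Y'$ is a frame. In general, pick points $v,v'$ of the set $X_O$ containing $t$, in two slots used by neither cycle. Then $[t]$ lies in the group generated by the elements $[(x,v,v')]$ with $x$ in the support of $t$, and the first case applies to these.

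List $X_O$ row by row, so that any ten consecutive points form a spread set. We call such a set a {\em window}. Vershik and Vsemirnov \cite{VV} give a presentation of the alternating group on the generators $t_i=(i,i+1,i+2)$ in which every relation either involves at most three consecutive generators, or says that two disjoint generators commute. The elements $[t_i]$ satisfy these relations. This defines $\theta$.

Call a spread set of size at least three {\em good} if $\theta(t)=[t]$ for all $3$-cycles $t$ on it. Windows are good. A spread union of two intersecting good sets is good, since their alternating groups generate that of the union. For $x\in X_O$ and a window $B$, let $B_x$ be obtained from $B$ by putting $x$ in place of the point in the same slot. If $B_x$ is good and $B'$ is $B$ shifted by one place, then
$$B'_x=(B_x\cap B'_x)\cup(B'_x\setminus\{x\})$$
is good. Starting from a window containing $x$, we see that all $B_x$ are good. Given a spread triple, choose $v,v'$ in one row and in two further slots. The three sets $\{x,v,v'\}$, with $x$ in the triple, are good, and hence so is their union. Thus $\theta(t)=[t]$ for every spread $3$-cycle.

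It follows that $\theta\rho$ agrees with the quotient map on $A$, $\xi_1(A)$ and $\phi_1(A)$. By (\ref{section}), every $g\in\Gamma^{10}$ acts on the image $N$ of $\theta$ by conjugation exactly as $\theta\rho(g)$ does. In particular, $N$ is normal in $Q$. The quotient $Q/N$ is an image of $\Gamma^{10}$ in which the ten commuting factors are identified. It is therefore abelian, and so trivial. Thus $g^{-1}\theta\rho(g)\in Z(Q)=1$ for all $g\in\Gamma^{10}$. This proves Proposition~\ref{quot}, and with it Theorem~\ref{thm2}.

\appendix
\section{Some growth types of finitely presented groups}\label{table}
Column 1 lists strict growth types supplied by Theorem~\ref{thm1}. Column 2 gives the range of the parameter, which may be any rational number in that range. Column 3 gives $3j(m)$, up to a bounded error, for the function $j$ used in Theorem~\ref{thm2}.
\begin{center}
\renewcommand{\arraystretch}{1.7}
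\begin{tabular}{|c|c|c|}\hline
type & parameter & $3j(m)$\\ \hline
$n^{\log n/(\log\log n)^\beta}$ & $1<\beta\le2$ & $(2/\beta)\log m$\\
$n^{\log n/(\log\log n)^\beta}$ & $0\le\beta\le1$ & $2\log m-\beta\log\log m$\\
$n^{(\log n)^\alpha}$ & $\alpha\ge1$ & $(\alpha+1)\log m$\\
$2^{2^{(\log n)^\delta}}$ & $0<\delta<1$ & $(6m)^\delta$\\
$2^{n^\gamma}$ & $0<\gamma\le\frac12$ & $6\gamma m$\\ \hline
\end{tabular}
\end{center}

\end{document}
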